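\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{clm}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\omg}{{\omega_1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{Lindel\"of non-$D$-spaces in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, a regular hereditarily Lindel\"of space which is not a $D$-space. Two other non-$D$-spaces are obtained in ZFC: a topological group whose countable power is Lindel\"of, and a Hausdorff space whose countable power is hereditarily Lindel\"of. A regular non-$D$-space of size $\omega_1$ with hereditarily Lindel\"of countable power exists if and only if $\mathfrak d=\omega_1$.
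\end{abstract}

\maketitle

\section{Introduction}

We study a covering property introduced by van Douwen and Pfeffer \cite{vDP}.

\begin{dfn}
A \emph{neighbourhood assignment} on a space $X$ is a family $\{U_x:x\in X\}$ of open sets with $x\in U_x$. A set $C\subseteq X$ is a \emph{kernel} of the assignment if $\bigcup_{x\in C}U_x=X$. A $T_1$ space is a \emph{$D$-space} if every neighbourhood assignment has a closed discrete kernel.
\end{dfn}

Van Douwen's problem asks whether every regular Lindel\"of space is a $D$-space. It is Problem 14 in the list of Hru\v s\'ak and Moore \cite{HM}, and it has also been posed for hereditarily Lindel\"of spaces and for paracompact spaces; see the surveys \cite{E,G}.

The earlier counterexamples all use additional axioms. From $\diamondsuit$, Soukup and Szeptycki \cite{SS1} built a Hausdorff, hereditarily Lindel\"of non-$D$-space of size $\omg$ whose finite powers are Lindel\"of. Later they obtained from $\diamondsuit$ a regular hereditarily Lindel\"of space which is not strongly $D$ \cite{SS2}. Recently Tsaban \cite{Ts} proved that CH gives a regular hereditarily Lindel\"of non-$D$-space of size $\omg$. He also announced that $\mathfrak d=\omg$ suffices for such a space, even with Lindel\"of countable power, and that under CH the countable power can be made hereditarily Lindel\"of. He left open whether it is consistent that all regular hereditarily Lindel\"of spaces are $D$-spaces.

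We show that it is not: \emph{there is, in ZFC, a zero-dimensional Hausdorff, hereditarily Lindel\"of space of size at most $\mathfrak c$ which is not a $D$-space} (Corollary \ref{maincor}). In particular, ZFC refutes the assertion that paracompact spaces are $D$-spaces. We also construct the following non-$D$-spaces:
\begin{itemize}
\item in ZFC, a zero-dimensional Hausdorff topological group $G$ with $G^\omega$ Lindel\"of (Theorem \ref{group});
\item in ZFC, a Hausdorff space $X$ with $X^\omega$ hereditarily Lindel\"of (Theorem \ref{haus});
\item from $\mathfrak d=\omg$, a zero-dimensional Hausdorff space $X$ of size $\omg$ with $X^\omega$ hereditarily Lindel\"of (Theorem \ref{dthm}).
\end{itemize}
The last item strengthens the theorem of \cite{SS1} and the results of \cite{Ts} quoted above, and its hypothesis is necessary. We do not know a ZFC example which is at once regular, hereditarily Lindel\"of, and Lindel\"of in all finite powers.

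Our spaces follow a scheme from \cite{SS1,Ts}. Each point $x$ carries a set $S_x$ of points, the assignment is $U_u=\{x:u\notin S_x\}$, and every closed discrete set is contained in some $S_x$. The use of truncations of the sets $S_x$ as limit points also appears in \cite{Ts}. In the main construction, two devices replace the enumerations provided by CH or $\diamondsuit$. The space is built in $\omg$ levels, each with a countable network, and closed discrete sets are enlarged to sets which are clopen in an auxiliary topology on each level. Distinct levels are then related by Moore's colouring \cite{M}.

Section \ref{pre} contains the facts on submodels and colourings that we need. The main example is constructed in Section \ref{constr} and the other three in Section \ref{further}. Open problems are collected in Section \ref{quest}.

\section{Preliminaries}\label{pre}

The Lindel\"of property includes no separation axiom here. A space is hereditarily Lindel\"of iff every family of basic open sets has a countable subfamily with the same union. Spaces with a countable network have this property.

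Finite sets of ordinals are identified with their increasing enumerations, and $a<b$ means $\max a<\min b$. A family of tuples is \emph{disjoint} if no two of its members share an entry.

A \emph{model} is a countable elementary submodel of $H(\vartheta)$ for a large regular $\vartheta$; see \cite{Do}. It is a \emph{limit model} if it is the union of a sequence of models $M_0\in M_1\in\cdots$. Any finitely many elements of $H(\vartheta)$ lie in some limit model.

\begin{fact}\label{models}
Let $M$ be a model and $k\geq1$.
\begin{enumerate}[(a)]
\item Countable elements of $M$ are subsets of $M$. An uncountable element of $M$ has infinitely many members in $M$.
\item If $\A_0\in M$ is a family of $k$-tuples, one of which has no entry in $M$, then $M$ contains an uncountable disjoint family $\A\subseteq\A_0$.
\item If $\A\in M$ is a disjoint family of $k$-tuples and $a\in\A\setminus M$, then $a$ has no entry in $M$.
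\end{enumerate}
\end{fact}

Part (a) is standard. For (b), take a maximal disjoint subfamily in $M$ and apply (a). For (c), note that $a$ is definable from $\A$ and any one of its entries.

\begin{dfn}
Let $k,n\geq1$. A colouring $o:[\omg]^2\to\omega$ \emph{realizes} $h:k\times n\to\omega$ if for all uncountable disjoint families $\A\subseteq[\omg]^k$ and $\B\subseteq[\omg]^n$ there are $a\in\A$ and $b\in\B$ such that $a<b$ and $o(a_i,b_j)=h(i,j)$ for all $i<k$, $j<n$.
\end{dfn}

The only deep result we quote is the following case of \cite[Theorem 5.3]{M}, a theorem of ZFC.

\begin{thm}[Moore]\label{moore}
There is $c:[\omg]^2\to2$ which realizes every $h:k\times1\to2$, for every $k\geq 1$.
\end{thm}

\begin{cor}\label{colour}
There is $o:[\omg]^2\to\omega$ which realizes every $h:k\times1\to\omega$, for every $k\geq1$.
\end{cor}

\begin{proof}
For $\gamma<\beta$, let $o(\gamma,\beta)$ be the least $m$ with $c(\omega\cdot\gamma+m,\omega\cdot\beta)=1$, or $0$ if there is none. Given $\A$, $\B$ and $h$, apply Theorem \ref{moore} to the sets $\{\omega\cdot a_i+m:i<k,\ m\leq h(i,0)\}$ for $a\in\A$ and the sets $\{\omega\cdot b_0\}$ for $b\in\B$, prescribing the value $1$ exactly where $m=h(i,0)$.
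\end{proof}

We use colourings through the next lemma, which is a standard reformulation.

\begin{lemma}\label{reflect}
Suppose that $o$ realizes $h:k\times n\to\omega$, that $\A\subseteq[\omg]^k$ is uncountable and disjoint, and that $M$ is a model containing $o$ and $\A$. For every $b\in[\omg\setminus M]^n$ there is $a\in\A\cap M$ with $o(a_i,b_j)=h(i,j)$ for all $i,j$.
\end{lemma}

\begin{proof}
Say that $a$ matches $b$ if $a<b$ and these equations hold. Suppose that no $a\in\A\cap M$ matches $b$. By elementarity, for every countable $\A'\subseteq\A$ there is $b'\in[\omg]^n$ which lies above all members of $\A'$ and is matched by none of them. So we can recursively choose $b^\nu\in[\omg]^n$ and $a^\nu\in\A$ for $\nu<\omg$ such that, whenever $\mu<\nu$, we have $a^\mu<b^\nu<a^\nu$ and $a^\mu$ does not match $b^\nu$. Then no $a^\mu$ matches any $b^\nu$, although $o$ realizes $h$.
\end{proof}

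\section{The Construction}\label{constr}

Fix $o$ as in Corollary \ref{colour}. The points of our space will be pairs $x=(\alpha,S)$, where $\alpha<\omg$ is the \emph{height} of $x$ and $S=S_x$ is a set of points of smaller height. For a finite family $\E$ of sets, write $x\equiv_\E z$ if for every $B\in\E$
\[
B\subseteq S_x\iff B\subseteq S_z\qquad\text{and}\qquad B\cap S_x=\emptyset\iff B\cap S_z=\emptyset.
\]
This is an equivalence relation with finitely many classes, and it becomes finer as $\E$ grows.

By recursion on $\alpha<\omg$ we define the set $X_\alpha$ of points of height $\alpha$ and a countable algebra $\B_\alpha=\{B_{\alpha,m}:m<\omega\}$ of subsets of $X_\alpha$. We write $\sigma_\alpha$ for the topology on $X_\alpha$ with base $\B_\alpha$. The symbols $X_{<\alpha}$, $X_{\leq\alpha}$ and $\B_{<\alpha}$ denote the corresponding unions. Suppose that $X_\gamma$ and $\B_\gamma$ are defined for all $\gamma<\alpha$.

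\begin{dfn}\label{thin}
A set $K\subseteq X_{<\alpha}$ is \emph{$\alpha$-thin} if for every $\delta<\alpha$:
\begin{enumerate}[\bf T(1)]
\item $K\cap X_\delta$ is clopen in $\sigma_\delta$;
\item for each $z\in X_\delta$ there is a finite $\E\subseteq\B_{<\delta}$ such that only finitely many heights occur in $\{x\in K\cap X_{<\delta}:x\equiv_\E z\}$.
\end{enumerate}
\end{dfn}

Let $X_\alpha$ consist of all pairs $(\alpha,S)$ with
\begin{equation}\label{point}
S=K\cup\bigcup_{\gamma<\alpha}B_{\gamma,o(\gamma,\beta)}
\end{equation}
for some $\alpha$-thin $K$ and some $\beta$ with $\alpha\leq\beta<\omg$. Let $\B_\alpha$ consist of those subsets of $X_\alpha$ which, for some finite $\E\subseteq\B_{<\alpha}$, are unions of $\equiv_\E$-classes of $X_\alpha$. This is a countable algebra; enumerate it as $\{B_{\alpha,m}:m<\omega\}$, with repetitions allowed. This completes the recursion.

Put $X=\bigcup_{\alpha<\omg}X_\alpha$. Give $X$ the topology whose basic open sets are
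\[
[z,F]=\{x\in X:S_x\cap F=S_z\cap F\}\qquad(z\in X,\ F\in[X]^{<\omega}).
\]
Points of different heights may carry the same set, so $X$ need not be Hausdorff. We will pass to a subspace at the end.

\begin{lemma}\label{basic}
Let $z\in X$ and $\delta<\omg$.
\begin{enumerate}[(a)]
\item If $z$ has height at least $\delta$, then $z\res\delta=(\delta,S_z\cap X_{<\delta})$ belongs to $X_\delta$, and $z\res\delta\equiv_\E z$ for all finite $\E\subseteq\B_{<\delta}$.
\item For every finite $F\subseteq X_{<\delta}$ there is a finite $\E\subseteq\B_{<\delta}$ such that the $\equiv_\E$-class of $z$ is contained in $[z,F]$.
\item If $z\in X_{\leq\delta}$, then every neighbourhood of $z$ contains the set $\{x\in X_{\leq\delta}:x\equiv_\E z\}$ for some finite $\E\subseteq\B_{<\delta}$. Hence $X_{\leq\delta}$ has a countable network.
\item If $H\subseteq F\subseteq X_\delta$ and $F$ is finite, then $B\cap F=H$ for some $B\in\B_\delta$.
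\item $|X|\leq\mathfrak c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $K$ is $\alpha$-thin and $\delta\leq\alpha$, then $K\cap X_{<\delta}$ is $\delta$-thin. Use this set and the same $\beta$ in \eqref{point}. The second assertion holds because members of $\B_{<\delta}$ are subsets of $X_{<\delta}$.

(b) By \textbf{T(1)} and \eqref{point}, $S_z\cap X_\gamma$ is $\sigma_\gamma$-clopen for every $\gamma$. So each $u\in F\cap X_\gamma$ lies in a member of $\B_\gamma$ which is either contained in $S_z$ or disjoint from $S_z$. Let $\E$ consist of one such set for each $u\in F$.

(c) This follows from (b), since $S_x\subseteq X_{<\delta}$ for all $x\in X_{\leq\delta}$.

(d) Distinct points of $X_\delta$ carry distinct subsets of $X_{<\delta}$. By (b), the algebra $\B_\delta$ separates them.

(e) For $x\in X_\alpha$, the set $S_x$ is the union of a subfamily of the countable family $\B_{<\alpha}$.
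\end{proof}

The work is done in the next theorem. Its first part uses that thin sets are small, and its second part that there are many of them.

\begin{thm}\label{mainthm}
\begin{enumerate}[(1)]
\item $X$ is hereditarily Lindel\"of.
\item Let $C\subseteq X$ be countable, and suppose that every point of $X$ has a neighbourhood containing only finitely many points of $C$. Then $C\subseteq S_y$ for some $y\in X$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\U$ be a family of basic open sets. Take a model $M$ containing $\U$, $o$, $\langle X_\alpha:\alpha<\omg\rangle$ and $\langle B_{\alpha,m}:\alpha<\omg,\ m<\omega\rangle$. Put $\delta=M\cap\omg$. Then $\B_{<\delta}\subseteq M$. Hence, for finite $\E\subseteq\B_{<\delta}$, each of the finitely many $\equiv_\E$-classes of $X$ is an element of $M$.

By Lemma \ref{basic}(c), countably many members of $\U$ cover $X_{\leq\delta}\cap\bigcup\U$. So it suffices to show that each $y\in\bigcup\U$ of height $\alpha>\delta$ is covered by $\U\cap M$. Fix such a $y$, together with $K$ and $\beta$ representing $S_y$ as in \eqref{point}. Fix also a finite $F$ with $[y,F]\in\U$.

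By Lemma \ref{basic}(b) there is a set $Q\in M$ with
\[
y\in Q\subseteq[y,F\cap X_{<\delta}].
\]
If $F\subseteq X_{<\delta}$, then $Q$ is contained in a member of $\U$, hence in a member of $\U\cap M$, and we are done. Otherwise let $r=|F\setminus X_{<\delta}|$, and let $\gamma_0<\dots<\gamma_{k-1}$ be the heights of the points of $F\setminus X_{<\delta}$. By Lemma \ref{basic}(d), choose $h:k\to\omega$ with
\[
B_{\gamma_i,h(i)}\cap F=S_y\cap F\cap X_{\gamma_i}\qquad(i<k).
\]

Call $a\in[\omg]^k$ \emph{good} if there are $U\in\U$ and points $u_0,\dots,u_{r-1}$ of $\bigcup_{i<k}X_{a_i}$ such that
\begin{equation}\label{good}
\Bigl\{x\in Q:\ \forall j<r\ \Bigl(u_j\in S_x\iff u_j\in\bigcup_{i<k}B_{a_i,h(i)}\Bigr)\Bigr\}\subseteq U.
\end{equation}
The family of good sets belongs to $M$. The set $\{\gamma_i:i<k\}$ is disjoint from $M$, and it is good, as witnessed by $[y,F]$ and the points of $F\setminus X_{<\delta}$. By Fact \ref{models}(b), $M$ contains an uncountable disjoint family $\A$ of good sets. Fix in $M$ a function assigning witnesses $U^a,u^a_0,\dots,u^a_{r-1}$ to each $a\in\A$.

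\begin{clm}\label{avoid}
There is an uncountable $\A'\subseteq\A$ in $M$ such that $u^a_j\notin K$ for all $a\in\A'\cap M$ and $j<r$.
\end{clm}

\begin{proof}
Pick $a^*\in\A\setminus M$. By Fact \ref{models}(c), all its entries are at least $\delta$. So the points $z_j=u^{a^*}_j\res\delta$ are defined and belong to $X_\delta$. Since $\delta<\alpha$, condition \textbf{T(2)} for $K$ applies to each $z_j$. As $\delta$ is a limit ordinal, we get a finite $\E\subseteq\B_{<\delta}$ and an $\varepsilon<\delta$ such that no point of $K$ with height in $[\varepsilon,\delta)$ is $\equiv_\E$-equivalent to any $z_j$. Let
\[
\A'=\{a\in\A:\min a\geq\varepsilon\text{ and }u^a_j\equiv_\E z_j\text{ for all }j<r\}.
\]
The classes of the points $z_j$ belong to $M$, so $\A'\in M$. By Lemma \ref{basic}(a) we have $a^*\in\A'$, so $\A'$ is uncountable. If $a\in\A'\cap M$, then $u^a_j$ has height in $[\varepsilon,\delta)$ and is equivalent to $z_j$. Thus $u^a_j\notin K$.
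\end{proof}

Since $\beta\geq\alpha>\delta$, Lemma \ref{reflect} gives $a\in\A'\cap M$ with $o(a_i,\beta)=h(i)$ for all $i<k$. By \eqref{point},
\[
S_y\cap X_{a_i}=(K\cap X_{a_i})\cup B_{a_i,h(i)}\qquad(i<k).
\]
No $u^a_j$ lies in $K$, so $u^a_j\in S_y$ iff $u^a_j\in\bigcup_{i<k}B_{a_i,h(i)}$. Now \eqref{good} yields $y\in U^a\in\U\cap M$.

\medskip
(2) Enumerate $C$ without repetitions as $\{c_n:n<N\}$, where $N\leq\omega$. Let $\alpha_n$ be the height of $c_n$, and fix $\alpha<\omg$ above every $\alpha_n$. Write $\B_{<\alpha}$ as an increasing union of finite families $\E_n$, $n<\omega$. Put
\[
K_n=\{x\in X_{\alpha_n}:x\equiv_{\E_n}c_n\},\qquad K=\bigcup_{n<N}K_n.
\]
If $\gamma\geq\alpha_n$, then members of $\B_\gamma$ are disjoint from $S_x$ for all $x\in X_{\alpha_n}$. So only $\E_n\cap\B_{<\alpha_n}$ matters in the definition of $K_n$, and $K_n\in\B_{\alpha_n}$.

\begin{clm}
$K$ is $\alpha$-thin.
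\end{clm}

\begin{proof}
Let $\delta<\alpha$ and $z\in X_\delta$. By the hypothesis on $C$ and Lemma \ref{basic}(c), there is a finite $\E\subseteq\B_{<\delta}$ such that
\[
Q=\{x\in X_{\leq\delta}:x\equiv_\E z\}
\]
contains only finitely many $c_n$. Suppose that $\E\subseteq\E_n$ and $x\in K_n\cap Q$. Then $\alpha_n\leq\delta$ and $c_n\equiv_\E x\equiv_\E z$, so $c_n\in Q$. It follows that $Q$ meets only finitely many $K_n$. This gives \textbf{T(2)}.

Moreover, $Q\cap X_\delta$ is a $\sigma_\delta$-neighbourhood of $z$. As $z$ was arbitrary, $\{K_n:\alpha_n=\delta\}$ is a locally finite family of clopen sets in $\sigma_\delta$. Its union $K\cap X_\delta$ is therefore clopen, which is \textbf{T(1)}.
\end{proof}

Let $y\in X_\alpha$ be given by \eqref{point} with this $K$ and with $\beta=\alpha$. Then $C\subseteq K\subseteq S_y$.
\end{proof}

Our main result follows.

\begin{cor}\label{maincor}
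There is a zero-dimensional Hausdorff, hereditarily Lindel\"of space of size at most $\mathfrak c$ which is not a $D$-space.
\end{cor}

\begin{proof}
Let $Y\subseteq X$ contain exactly one point from each fibre of the map $x\mapsto S_x$. This map embeds $Y$ in the Cantor cube $2^X$, so $Y$ is zero-dimensional and Hausdorff. It is hereditarily Lindel\"of by Theorem \ref{mainthm}(1), and $|Y|\leq\mathfrak c$ by Lemma \ref{basic}(e).

For $u\in Y$ put $U_u=\{x\in Y:u\notin S_x\}$. This set is open. It contains $u$, because the members of $S_u$ have smaller height than $u$.

Let $C$ be closed and discrete in $Y$. Then $C$ is countable, as $Y$ is Lindel\"of. Every point of $X$ has the same neighbourhoods as some point of $Y$, so Theorem \ref{mainthm}(2) applies and gives $y\in X$ with $C\subseteq S_y$. We may take $y\in Y$. Then $y\notin U_u$ for all $u\in C$, so $C$ is not a kernel.
\end{proof}

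\section{Further examples}\label{further}

We now turn to powers. The examples below do not use Theorem \ref{moore}.

\subsection*{A topological group}

\begin{thm}\label{group}
There is a zero-dimensional Hausdorff topological group $G$ of size at most $\mathfrak c$ such that $G^\omega$ is Lindel\"of and $G$ is not a $D$-space.
\end{thm}

The elements of $G$ will be hereditarily countable sets, and $\rk$ denotes the von Neumann rank. For hereditarily countable $z$ and finite $F$, let $[z,F]$ now denote the collection of hereditarily countable $x$ with $x\cap F=z\cap F$. Call $z$ an \emph{accumulation point} of $p$ if $[z,F]\cap p$ is infinite for every finite $F$. By recursion on rank we define $G$ and the \emph{primitive} sets:
\begin{itemize}
\item $p$ is primitive iff $p$ is a countable subset of $G$ and no $z\in G$ with $\rk z<\rk p$ is an accumulation point of $p$;
\item $x\in G$ iff $x$ is a union of finitely many primitive sets.
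\end{itemize}
The first clause refers only to members of $G$ of rank less than $\rk p$, so the recursion is legitimate.

Subsets of primitive sets are primitive. Thus $G$ is a family of countable subsets of $G$, closed under subsets and finite unions. With symmetric difference, it is a subgroup of the compact group $2^G$. We give $G$ the subspace topology, for which the sets $[z,F]\cap G$ form a base. All members of $G$ are hereditarily countable, so $|G|\leq\mathfrak c$.

\begin{lemma}\label{miss}
Let $M$ be a limit model, let $\A\in M$ be an uncountable disjoint family of $k$-tuples from $G$, and let $y\in G$. Then some member of $\A\cap M$ has no entry in $y$.
\end{lemma}

\begin{proof}
Write $y=\bigcup_{j<m}p_j$ with each $p_j$ primitive. In the chain defining $M$, choose a model $N$ such that $\A\in N$ and $\delta=N\cap\omg$ is not the rank of any $p_j$. Pick $a\in\A\setminus N$ and put $z_i=a_i\cap N$. Then $z_i\in G$ and $\rk z_i\leq\delta$. Let
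\[
J=\{(i,j)\in k\times m:\rk p_j\leq\rk z_i\}.
\]
For $(i,j)\in J$ we have $\rk p_j<\delta$ and $\rk p_j\leq\rk a_i$. For $(i,j)\notin J$, the point $z_i$ is not an accumulation point of $p_j$. So there is a finite $F$ such that $[z_i,F]\cap p_j$ is finite for all $(i,j)\notin J$.

Let $\A'$ consist of those $a'\in\A$ such that $a'_i\cap F\cap N=a_i\cap F\cap N$ for all $i<k$, and $\rk a'_i\geq\rk p_j$ for all $(i,j)\in J$. Then $a\in\A'\in N$, so $\A'\cap N$ is infinite.

Let $a'\in\A'\cap N$. If $(i,j)\in J$, then $a'_i\notin p_j$ by the condition on ranks. Also $a'_i\subseteq N$, whence $a'_i\in[z_i,F]$. Since $\A$ is disjoint, all but finitely many such $a'$ satisfy $a'_i\notin p_j$ for $(i,j)\notin J$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
Let $\U$ be a cover of $G^\omega$ by basic open sets, and let $M$ be a limit model containing $G$ and $\U$. We show that $\U\cap M$ covers any given $y\in G^\omega$. The point $\langle y_j\cap M:j<\omega\rangle$ of $G^\omega$ lies in some
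\[
U=\{x\in G^\omega:x_j\cap F_j=y_j\cap M\cap F_j\text{ for all }j<n\}\in\U,
\]
where the $F_j\subseteq G$ are finite. Let $V$ be defined in the same way from the sets $F_j\cap M$. Then $y\in V\in M$. Let $a^*$ be a $k$-tuple listing $\bigcup_{j<n}F_j\setminus M$. If $k=0$, then $U=V$ and we are done.

Otherwise, put $P=\{(i,j):a^*_i\in F_j\}$, and for $a\in G^k$ let
\[
U(a)=\{x\in V:a_i\notin x_j\text{ for all }(i,j)\in P\}.
\]
Then $U(a^*)=U$. By Fact \ref{models}(b), $M$ contains an uncountable disjoint family $\A$ of tuples $a$ with $U(a)\in\U$. By Lemma \ref{miss}, some $a\in\A\cap M$ has no entry in $\bigcup_{j<n}y_j$. Hence $y\in U(a)\in\U\cap M$.

Finally, assign to $u\in G$ its neighbourhood $U_u=\{x\in G:u\notin x\}$. A closed discrete $C\subseteq G$ is countable and has no accumulation point in $G$. So $C$ is primitive, and thus is itself a point of $G$. This point lies in no $U_u$ with $u\in C$.
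\end{proof}

\subsection*{Hereditarily Lindel\"of powers}

The two remaining examples are instances of one construction. Suppose that we are given:
\begin{itemize}
\item an uncountable cardinal $\lambda\leq\mathfrak c$ and a second countable, zero-dimensional Hausdorff topology $\rho$ on $\lambda$;
\item a set $I$, which is $\{0\}$ or $\{0,1\}$, and a function $c:\lambda\times\lambda\to I$ vanishing on the diagonal;
\item countable sets $K_\beta\subseteq\beta$ for $\beta<\lambda$.
\end{itemize}
Put
\[
U^1_\alpha=\{\beta<\lambda:\alpha\in K_\beta\text{ or }c(\alpha,\beta)=1\},\qquad U^0_\alpha=\lambda\setminus U^1_\alpha.
\]
From now on, $X$ is $\lambda$ with the topology generated by $\rho$ and the sets $U^\iota_\alpha$ for $\alpha<\lambda$ and $\iota\in I$. It is Hausdorff, and it is zero-dimensional if $I=\{0,1\}$. The family $\{U^0_\alpha:\alpha<\lambda\}$ is a neighbourhood assignment, and \emph{no subset of any $K_\beta$ is a kernel of it}, since the point $\beta$ is left uncovered.

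Call $c$ \emph{generic} if the following holds. Let $M$ be a model containing $c$ and an uncountable disjoint $\A\subseteq[\lambda]^k$. Let $E\subseteq\lambda\setminus M$ be finite, and let $g,h:k\times E\to I$. Then there is $a\in\A\cap M$ with
\[
c(a_i,e)=g(i,e)\quad\text{and}\quad c(e,a_i)=h(i,e)\qquad(i<k,\ e\in E).
\]

\begin{prop}\label{powers}
If $c$ is generic and every $K_\beta$ is a discrete subspace of $X$, then $X^\omega$ is hereditarily Lindel\"of.
\end{prop}

\begin{proof}
Basic open subsets of $X^\omega$ depend on finitely many coordinates, so it is enough to treat $X^n$ for finite $n$. We use induction on $n$, the case $n=0$ being trivial. Fix a countable base for $\rho$, and use it to form the basic open sets of $X$ and its powers.

Let $\U$ be a family of basic open subsets of $X^n$. Let $M=\bigcup_lM_l$ be a limit model with $\U$, this countable base and all the above data in $M_0$. The points of $X^n$ having two equal entries, or an entry in $M$, form a countable union of copies of $X^{n-1}$. So it suffices to cover by $\U\cap M$ each $y\in\bigcup\U$ whose entries are distinct and lie outside $M$.

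Let $y\in U\in\U$; we may assume $U\notin M$. Separating the indices in $M$ from the others, write $U=U(a^*)$. Here $a^*\in[\lambda\setminus M]^k$ with $k\geq1$, and
\[
U(a)=\{x\in V:x_j\in U^{g(i,j)}_{a_i}\text{ for all }(i,j)\in P\}
\]
for some open $V\in M$, some $P\subseteq k\times n$ and some $g:P\to I$. By Fact \ref{models}(b), $M$ contains an uncountable disjoint $\A\subseteq[\lambda]^k$ with $U(a)\in\U$ for all $a\in\A$. Discarding finitely many models, assume $\A\in M_0$. Let
\[
R_l=\{a\in\A\cap(M_{l+1}\setminus M_l):c(a_i,y_j)=g(i,j)\text{ for all }(i,j)\in P\}.
\]

\begin{clm}
Every $a'\in\A\setminus M_{l+1}$ is in the closure of $R_l$ in $X^k$.
\end{clm}

\begin{proof}
A basic neighbourhood of $a'$ has the form $O\cap O'$, where $O\in M_{l+1}$ and $O'$ is defined by finitely many conditions $x_i\in U_e^{h(i,e)}$ with $e\notin M_{l+1}$. The family $\A'=(\A\cap O)\setminus M_l$ belongs to $M_{l+1}$ and contains $a'$, so it is uncountable. By genericity, some $a\in\A'\cap M_{l+1}$ satisfies both the equations defining $R_l$ and the equations $c(e,a_i)=h(i,e)$ for the relevant pairs $(i,e)$. Since $K_{a_i}\subseteq M_{l+1}$, none of these $e$ lies in $K_{a_i}$. Hence $a\in R_l\cap O\cap O'$.
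\end{proof}

In particular, the pairwise disjoint sets $R_l$ are nonempty, and $R_{l+1}\subseteq\overline{R_l}$. We claim that some $a\in\bigcup_lR_l$ has no entry in $\bigcup_{j<n}K_{y_j}$.

If not, label each $a\in\bigcup_lR_l$ with a pair $(i,j)$ such that $a_i\in K_{y_j}$. As $K_{y_j}$ is discrete and $\A$ is disjoint, $a$ has an open neighbourhood $O_a$ containing no other tuple with the same label. Starting with any $a^{kn}\in R_{kn}$ and going downwards, choose
\[
a^l\in R_l\cap\bigcap_{l<l'\leq kn}O_{a^{l'}}\qquad(l<kn).
\]
This is possible because the open set on the right contains $a^{l+1}\in\overline{R_l}$. We obtain $kn+1$ different labels in $k\times n$, a contradiction.

For $a$ as claimed, $y_j\in U^{g(i,j)}_{a_i}$ for all $(i,j)\in P$. Since $y\in V$, we get $y\in U(a)\in\U\cap M$.
\end{proof}

A space is \emph{dually discrete} if every neighbourhood assignment has a discrete kernel, not necessarily closed \cite{vMTW}. Every $D$-space is dually discrete.

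\begin{thm}\label{haus}
There is a Hausdorff space $X$ of size $\mathfrak c$ such that $X^\omega$ is hereditarily Lindel\"of and $X$ is not dually discrete.
\end{thm}

\begin{proof}
Take $\lambda=\mathfrak c$ and $I=\{0\}$. The constant function $c$ is trivially generic. As $\mathfrak c$ has uncountable cofinality, we can list $[\mathfrak c]^{\leq\omega}$ as $\{C_\beta:\beta<\mathfrak c\}$ with $C_\beta\subseteq\beta$, allowing repetitions. The subspace topology on $\beta$ depends only on the sets $K_\xi$ for $\xi<\beta$. So we may recursively put $K_\beta=C_\beta$ if $C_\beta$ is discrete, and $K_\beta=\emptyset$ otherwise.

By Proposition \ref{powers}, $X^\omega$ is hereditarily Lindel\"of. Hence every discrete subset of $X$ is countable, and so equals some $K_\beta$. It is therefore not a kernel of $\{U^0_\alpha:\alpha<\mathfrak c\}$.
\end{proof}

For a regular space we need a generic function with two values. It comes from the oscillation method of Todor\v cevi\'c \cite[Chapter 1]{To}, to whom the next lemma is due. We include a proof of the form that we use.

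\begin{lemma}\label{osc}
If $\mathfrak b=\omg$, then there is $o:[\omg]^2\to\omega$ which realizes every $h:k\times n\to\omega$, for all $k,n\geq1$.
\end{lemma}

\begin{proof}
Let $\langle f_\alpha:\alpha<\omg\rangle$ be a $<^*$-increasing unbounded sequence of increasing functions in $\omega^\omega$. For $\alpha<\beta$, let $\osc(\alpha,\beta)$ be the number of $m$ with $f_\alpha(m)\leq f_\beta(m)$ and $f_\alpha(m+1)>f_\beta(m+1)$. We first prove:
\begin{itemize}
\item[$(*)$] For all uncountable disjoint $\A\subseteq[\omg]^k$ and $\B\subseteq[\omg]^n$ there is $d:k\times n\to\omega$ such that, for every $l<\omega$, some $a\in\A$ and $b\in\B$ satisfy $a<b$ and $\osc(a_i,b_j)=d(i,j)+l$ for all $i,j$.
\end{itemize}
For a $k$-tuple $s$ of finite sequences and $N<\omega$, put
\[
\A(s,N)=\{a\in\A:s_i\subseteq f_{a_i}\text{ and }f_{a_i}(|s_i|)>N\text{ for all }i<k\}.
\]
Call $s$ a \emph{stem} of $\A$ if every $\A(s,N)$ is uncountable.

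Every uncountable disjoint family $\A$ has a stem whose sequences all have length at least a prescribed $L$. To see this, increase $L$ and shrink $\A$ so that $f_{a_i}\res L$ does not depend on $a$, and $f_{a_0}(m)\leq f_{a_i}(m)$ for $m\geq L$. Let $Z$ be the set of condensation points of $\{(f_{a_i})_{i<k}:a\in\A\}$ in the compact metrizable space $((\omega+1)^\omega)^k$. It is compact and contains all but countably many of these tuples. Any uncountably many $f_\alpha$ are unbounded, so $\{z_0:z\in Z\}$ is not a compact subset of $\omega^\omega$. Hence $z_0(m)=\omega$ for some $z\in Z$ and $m\geq L$, and then $z_i(m)=\omega$ for all $i$. The longest finite-valued initial segments of the $z_i$ form the required stem.

Now take a countable $\A_0\subseteq\A$ meeting every nonempty $\A(s,N)$, and take $\gamma<\omg$ above all members of $\A_0$. Shrink $\B$ so that, for some $m_0$, every $b\in\B$ lies above $\gamma$ and satisfies $f_\gamma(m)\leq f_{b_j}(m)$ for all $j<n$ and $m\geq m_0$.

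Write $\|s\|$ for the largest value occurring in $s$. Choose stems $s^0,t^0,s^1,t^1,\dots$, alternately of $\A$ and of $\B$, so that all sequences in each stem are nonempty and longer than those in the preceding stems, and
\[
s^{l+1}\text{ is a stem of }\A(s^l,\|t^l\|),\qquad t^{l+1}\text{ is a stem of }\B(t^l,\|s^{l+1}\|).
\]
Given $l$, pick $a\in\A_0\cap\A(s^l,\|t^l\|)$. Choose $m_1\geq m_0$ with $f_{a_i}(m)\leq f_\gamma(m)$ for all $i<k$ and $m\geq m_1$. Then pick $b\in\B(t^l,\max_if_{a_i}(m_1))$. Since the functions are increasing,
\begin{align*}
f_{a_i}>f_{b_j}&\quad\text{on }[\,|s^p_i|,|t^p_j|\,)\text{ for }p\leq l,\\
f_{a_i}\leq f_{b_j}&\quad\text{on }[\,|t^p_j|,|s^{p+1}_i|\,)\text{ for }p<l,\text{ and on }[\,|t^l_j|,\omega).
\end{align*}
So exactly $l$ values $m\geq|s^0_i|$ contribute to $\osc(a_i,b_j)$. The number $d(i,j)$ of smaller values that contribute depends only on $s^0_i$ and $t^0_j$. This proves $(*)$.

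Fix distinct $r_\alpha\in2^\omega$ for $\alpha<\omg$. List all functions $\pi:2^q\times2^q\to\omega$, $q<\omega$, as $\langle\pi_l:l<\omega\rangle$, so that each of them is repeated on arbitrarily long intervals of indices. Put $o(\alpha,\beta)=\pi(r_\alpha\res q,r_\beta\res q)$, where $\pi=\pi_{\osc(\alpha,\beta)}$ has domain $2^q\times2^q$.

Given $\A$, $\B$ and $h$, shrink the families so that, for some $q$, the sequences $r_{a_i}\res q$, $i<k$, are distinct and independent of $a\in\A$, and likewise for $\B$. Take $\pi$ with $\pi(r_{a_i}\res q,r_{b_j}\res q)=h(i,j)$. Apply $(*)$ with an $l$ such that $\pi_{d(i,j)+l}=\pi$ for all $i,j$.
\end{proof}

\begin{thm}\label{dthm}
The following are equivalent:
\begin{enumerate}[(1)]
\item $\mathfrak d=\omg$;
\item there is a zero-dimensional Hausdorff non-$D$-space $X$ of size $\omg$ such that $X^\omega$ is hereditarily Lindel\"of;
\item there is a $T_1$ Lindel\"of non-$D$-space of size $\omg$.
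\end{enumerate}
\end{thm}

\begin{proof}
Clearly (2) implies (3). It is known that (3) implies (1): Lindel\"of spaces of size less than $\mathfrak d$ are Menger, and $T_1$ Menger spaces are $D$-spaces by Aurichi's theorem \cite{Au}.

Assume (1), so that also $\mathfrak b=\omg$. Take $\lambda=\omg$, $I=\{0,1\}$, and $o$ from Lemma \ref{osc}. For $\alpha<\beta$, let $c(\alpha,\beta)$ and $c(\beta,\alpha)$ be the last two binary digits of $o(\alpha,\beta)$, and let $c(\alpha,\alpha)=0$. Lemma \ref{reflect}, applied to the colouring $o\bmod4$, shows that $c$ is generic.

In a countable metric space $\{z_n\}_n$ with metric $d$, there are $\omg$ closed discrete sets such that every closed discrete set is contained in one of them. Indeed, for $f\in\omega^\omega$ the set
\[
C_f=\{x:d(x,z_n)\geq2^{-f(n)}\text{ whenever }z_n\neq x\}
\]
is closed and discrete. It grows with $f$, and every closed discrete set is contained in some $C_f$. So it suffices to let $f$ range over a pointwise cofinal family of size $\mathfrak d=\omg$.

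For $\gamma<\omg$, let $\tau_\gamma$ be the topology on $\gamma$ generated by the traces of $\rho$ and of the sets $U^\iota_\alpha$ with $\alpha<\gamma$ and $\iota\in I$. It is second countable, zero-dimensional and Hausdorff, hence metrizable. It depends only on the sets $K_\beta$ for $\beta<\gamma$. Once these are defined, fix a family $\{C_{\gamma,\xi}:\xi<\omg\}$ of $\tau_\gamma$-closed discrete sets as in the preceding paragraph. Using a surjection $\beta\mapsto(\gamma_\beta,\xi_\beta)$ from $\omg$ onto $\omg\times\omg$ with $\gamma_\beta\leq\beta$, define recursively $K_\beta=C_{\gamma_\beta,\xi_\beta}$.

The topology that $X$ induces on $\gamma$ refines $\tau_\gamma$. So each $K_\beta$ is discrete in $X$, and $X^\omega$ is hereditarily Lindel\"of by Proposition \ref{powers}.

Let $C\subseteq X$ be closed and discrete; it is countable. For each point choose a basic neighbourhood containing at most one point of $C$. By closing off, find $\gamma<\omg$ such that $C\subseteq\gamma$ and the neighbourhoods chosen for points of $\gamma$ involve only indices below $\gamma$. Then $C$ is closed and discrete in $\tau_\gamma$, so $C\subseteq K_\beta$ for some $\beta$. Thus $C$ is not a kernel of $\{U^0_\alpha:\alpha<\omg\}$.
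\end{proof}

Under CH we can let $\{C_{\gamma,\xi}:\xi<\omg\}$ list all $\tau_\gamma$-discrete subsets of $\gamma$. The same proof then gives a space as in (2) which is not even dually discrete.

\section{Questions}\label{quest}

Consider three properties: regularity, the hereditary Lindel\"of property, and having Lindel\"of finite powers. By Corollary \ref{maincor} and Theorems \ref{group} and \ref{haus}, any two of them hold in some Hausdorff non-$D$-space in ZFC. We obtained all three only from $\mathfrak d=\omg$.

\begin{question}
Is there, in ZFC, a regular hereditarily Lindel\"of non-$D$-space $X$ whose finite powers are Lindel\"of? Can $X^\omega$ be hereditarily Lindel\"of?
\end{question}

The least size of a regular Lindel\"of non-$D$-space lies between $\mathfrak d$ and $\mathfrak c$. It equals $\mathfrak d$ when $\mathfrak d=\omg$ or $\mathfrak d=\mathfrak c$.

\begin{question}
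Is there always a regular (hereditarily) Lindel\"of non-$D$-space of size $\mathfrak d$?
\end{question}

Our examples without discrete kernels are either only known to be Hausdorff or use CH.

\begin{question}
Is there, in ZFC, a regular Lindel\"of space which is not dually discrete?
\end{question}

\end{document}
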